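\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm, hyperref}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{con}{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Knaster's problem fails for four points in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every sphere we find four points and a continuous real function that is not constant on any rotated copy of these points. For maps to the plane three points suffice. Together with the theorems of Hopf and Floyd, this decides Knaster's problem in all dimensions and disproves the weak Knaster conjecture. With five points the function can be a norm.
\end{abstract}

\maketitle

\section{Introduction}

The following statement goes back to Knaster~\cite{kna1947}.

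\begin{con}
\label{knaster}
Put $m=d-k+1$. For every $m$-point subset $X$ of the unit sphere $S^{d-1}\subset\mathbb R^d$ and every continuous $f:S^{d-1}\to\mathbb R^k$, there is $\rho\in SO(d)$ such that $f$ is constant on $\rho X$.
\end{con}

It is true for $m=2$ (Hopf~\cite{hopf1944}) and for $d=3$, $k=1$ (Floyd~\cite{floyd1955}). For $k\ge2$, $m\ge3$ it was disproved in~\cite{mak1986,bb1989,chen1998,hiri2005}. For $k=1$, Kashin and Szarek~\cite{kasha2003} disproved it for large $d$, and Hinrichs and Richter~\cite{hiri2005} for $d=61,63,65$ and $d\ge67$. To our knowledge the other dimensions $d\ge4$ have remained open.

Positive results are known for symmetric sets. Let $q=p^r$ be a prime power. Karasev and Volovikov~\cite{kv2010} proved Conjecture~\ref{knaster} for a $(Z_p)^r$-orbit with one point removed, in two cases: $k=1$, with the sphere taken in the zero-sum subspace of the group algebra ($d=q-1$), and $k=2$, $q$ odd, with the sphere taken in the whole group algebra ($d=q$). See~\cite{kar2010,bk2014} for later results on orbits and their subsets. It was conjectured that no symmetry is needed once the dimension is large enough \cite[Conjecture~1.1]{bk2014}, \cite[Conjecture~2]{dk2011}.

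\begin{con}[The weak Knaster conjecture]
\label{weak}
For all $m$ and $k$ there is $d=d(m,k)$ such that every continuous $f:S^{d-1}\to\mathbb R^k$ is constant on some rotated copy of any given $m$-point set.
\end{con}

Bukh and Karasev~\cite{bk2014} single out $(m,k)=(4,1)$ and $(3,2)$ as the first open cases. The recent survey \cite[Problem~49]{ls2026} asks whether $d\ge m^2$ is enough for $k=1$. Here we decide both conjectures for all values of the parameters.

\begin{defn}
Denote by $K(d,k,m)$ the following statement: for every $m$-point set $X\subset S^{d-1}$ and every continuous $f:S^{d-1}\to\mathbb R^k$ there is $\rho\in SO(d)$ such that $f$ is constant on $\rho X$.
\end{defn}

\begin{thm}
\label{main}
Let $d\ge2$, $k\ge1$, $m\ge2$. Then $K(d,k,m)$ is true if and only if
$$
m=2\ \text{ and }\ k\le d-1,\qquad\text{or}\qquad m=3,\ k=1\ \text{ and }\ d\ge3.
$$
In particular, Conjecture~\ref{knaster} with $k=1$ is false for every $d\ge4$, and Conjecture~\ref{weak} is false whenever $m\ge3$ and $(m,k)\ne(3,1)$.
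\end{thm}

The positive half is due to Hopf and Floyd; what is new is that $K(d,1,4)$ and $K(d,2,3)$ fail for every $d$. It follows that the orbit hypothesis can be dropped from the first result of~\cite{kv2010} exactly when $q\le4$, and from the second exactly when $q=3$.

Our four-point set is $\{e^{-i\theta},1,e^{i\theta},-1\}$, placed on a great circle, with $\theta$ small. The proof uses its antipodal pair, so it says nothing about even functions. These matter, because Milman's deduction of Dvoretzky's theorem from Conjecture~\ref{knaster}~\cite{mil1988} applies the conjecture to a norm, and the counterexample of~\cite{kasha2003} is a norm. One more point takes care of them.

\begin{thm}
\label{norm}
For every $d\ge2$ there are a norm on $\mathbb R^d$ and a five-point set $X\subset S^{d-1}$ such that the norm is not constant on $\rho X$ for any $\rho\in O(d)$.
\end{thm}

Two questions are left open. We do not know whether four points suffice in Theorem~\ref{norm}. Also, our sets depend on $d$, so we do not decide whether each fixed set has the Knaster property in a sufficiently high dimension depending on that set.

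\section{Second derivatives along great circles}
\label{derivatives}

The counterexamples rest on the fact that a strictly convex function of one variable takes no value three times. The same kind of obstruction is used for collinear points in Euclidean Ramsey theory~\cite{egmrss1973}. No function on a sphere is strictly convex along all great circles, and in this section we construct a substitute.

\begin{defn}
For a smooth function $u$ on $S^{d-1}$ and an orthonormal pair $x,v\in\mathbb R^d$, denote by $u'$ and $u''$ the first and second derivatives of $u(x\cos t+v\sin t)$ at $t=0$.
\end{defn}

Thus $u'$ and $u''$ are continuous functions on the compact space of pairs $(x,v)$, and they obey the usual product and chain rules. An inequality is said to hold at $x$ if it holds for all $v$. Distances on the sphere are geodesic, and an \emph{arc} is an arc of a great circle.

\begin{lem}
\label{corrugation}
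Let $\ell_1,\ldots,\ell_n$ be smooth functions on $S^{d-1}$ and let $\eta>0$. There are smooth functions $h,\phi,\lambda$ on $S^{d-1}$ such that everywhere
$$
\Bigl|h''+\lambda\phi''-\sum_{j=1}^n(\ell_j')^2\Bigr|\le\eta .
$$
If all $\ell_j$ are odd, then $h$ can be taken even and $\phi,\lambda$ odd. If all $\ell_j$ are even, then $h,\phi,\lambda$ can be taken even.
\end{lem}

The proof is a corrugation in the manner of Nash~\cite{nash1954}; a similar step is used for the Monge--Amp\`ere equation in~\cite{lp2017}. It was suggested by the holonomic approximation theorem~\cite{em2002}, which gives strictly convex functions near suitably wiggled hypersurfaces. We need none of these results.

\begin{proof}
Start with $h=\phi=\lambda=0$. It suffices to show how to add one term $(\ell')^2$ to $h''+\lambda\phi''$ with an arbitrarily small error. For large $N$ put
$$
\sigma=N^{-3/2}\sin N\ell,\qquad \tau=-\tfrac14N^{-2}\cos 2N\ell,
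$$
$$
\tilde h=h-\lambda\sigma+\tau,\qquad \tilde\phi=\phi+\sigma,\qquad \tilde\lambda=\lambda-2N\sigma .
$$
These formulas preserve the required parities. The two terms $\pm\lambda\sigma''$ cancel, and we get
$$
(\tilde h''+\tilde\lambda\tilde\phi'')-(h''+\lambda\phi'')
=\tau''-2N\sigma\sigma''-2N\sigma\phi''-2\lambda'\sigma'-\lambda''\sigma .
$$
The last three terms are $O(N^{-1/2})$, uniformly in $(x,v)$, while
$$
\tau''=(\ell')^2\cos2N\ell+O(N^{-1}),\qquad
-2N\sigma\sigma''=2(\ell')^2\sin^2N\ell+O(N^{-1}).
$$
Since $\cos2N\ell+2\sin^2N\ell=1$, the total is $(\ell')^2+O(N^{-1/2})$.
\end{proof}

The coordinate functions satisfy $\sum_j(x_j')^2=|v|^2=1$. Hence there are an even function $h$ and odd functions $\phi,\lambda$ with
\begin{equation}
\label{positive}
h''+\lambda\phi''\ge\tfrac12\quad\text{everywhere}.
\end{equation}

\section{Reformulations}
\label{reformulations}

We deduce Theorems~\ref{main} and~\ref{norm} from three more precise statements. In all of them $d\ge2$ is arbitrary.

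\begin{thm}
\label{three}
There are $\delta>0$ and a smooth map $f:S^{d-1}\to\mathbb R^2$ that is not constant on any three distinct points of an arc of length at most $\delta$.
\end{thm}

\begin{thm}
\label{four}
There are $\delta>0$ and a smooth function $f:S^{d-1}\to\mathbb R$ with the following property. If $x_1,x_2,x_3$ are distinct points of an arc of length at most $\delta$, and $x_4$ is within distance $\delta$ of $-x_1$, then $f$ is not constant on $\{x_1,x_2,x_3,x_4\}$.
\end{thm}

\begin{thm}
\label{five}
Let $T=\{0,1,2,3,6\}$. For every sufficiently small $\theta>0$ there is a continuous even function $f:S^{d-1}\to\mathbb R$ that is not constant on $\{\gamma(\theta t):t\in T\}$ for any unit-speed great circle $\gamma$.
\end{thm}

Let us prove Theorem~\ref{main}. The hypotheses on the points in Theorems~\ref{three} and~\ref{four} are invariant under rotations, so $K(d,2,3)$ and $K(d,1,4)$ are false. A counterexample remains one if we add points to $X$ or zero coordinates to $f$. This covers $m\ge4$, and $m=3$ with $k\ge2$. The inclusion $S^{d-1}\subset\mathbb R^k$ refutes $K(d,k,2)$ for $k\ge d$, and a coordinate function on the circle refutes $K(2,1,3)$. In the remaining cases we restrict $f$ to a great subsphere $S^k$, respectively $S^2$, containing $X$. Then we apply Hopf's theorem, which is $K(k+1,k,2)$, or Floyd's theorem, which is $K(3,1,3)$, and extend the resulting rotation by the identity.

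By compactness of $O(d)$, in each counterexample the diameter of $f(\rho X)$ is bounded away from zero. So the counterexamples survive small perturbations of $X$ and uniformly small perturbations of $f$. For instance, $f$ can be taken polynomial, and for $d\ge4$ the four points can be taken linearly independent.

This stability also gives Theorem~\ref{norm}. We may assume that the even function $f$ of Theorem~\ref{five} is smooth. Put $\|x\|=|x|\bigl(1+cf(x/|x|)\bigr)$. For small $c>0$ the Hessian of $\|x\|^2$ is positive definite away from the origin, so $\|\cdot\|$ is a norm. On the sphere it has the same level sets as $f$.

Note that $\delta$ in Theorem~\ref{four} has to tend to zero as $d$ grows. Let $p$ be a prime with $5\le p\le d+1$. In a regular $p$-gon on a great circle take three consecutive vertices $x_1,x_2,x_3$ and a vertex $x_4$ nearest to $-x_1$. These points lie in a $Z_p$-orbit with one point removed. By \cite[Theorem~1]{kv2010} every continuous function is constant on a rotated copy of them, and therefore $\delta<4\pi/p$.

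\section{Proof of Theorem~\ref{three}}

Take $h,\phi,\lambda$ from~\eqref{positive} and put $f=(h,\phi)$. Choose $\delta$ so small that the oscillation of $\lambda$ on any arc of length $\delta$, multiplied by $\max|\phi''|$, is less than $\frac12$. Given such an arc, let $c$ be the value of $\lambda$ at one of its points. On the arc we have
$$
(h+c\phi)''\ge\tfrac12-|c-\lambda|\,|\phi''|>0 .
$$
So $h+c\phi$ is strictly convex there and takes each value at most twice. Hence so does $f$.

\section{Proof of Theorem~\ref{four}}

Take $h,\phi,\lambda$ from~\eqref{positive} again. The function $H=h+\lambda\phi+C\phi^2$ is even. At the points where $\phi=0$ we have
$$
H''=h''+\lambda\phi''+2\lambda'\phi'+2C(\phi')^2\ge\frac12-\frac{(\lambda')^2}{2C}\ge\frac14,
$$
provided the constant $C$ is large. Put
$$
f=H+\epsilon\phi ,
$$
with $\epsilon>0$ so small that $f''>0$ wherever $\phi=0$. By compactness there is $\kappa>0$ such that $f''>0$ wherever $|\phi|\le\kappa$. Since $H$ is even and $\phi$ is odd,
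$$
f(x)-f(-x)=2\epsilon\phi(x).
$$

Let $L$ be a Lipschitz constant for $f$ and $\phi$, and choose $\delta>0$ with $L\delta/(2\epsilon)+L\delta\le\kappa$. Suppose that $f$ is constant on points $x_1,\ldots,x_4$ as in the theorem. Then
$$
2\epsilon|\phi(x_1)|=|f(x_4)-f(-x_1)|\le L\delta,
$$
so $|\phi|\le\kappa$ on the whole arc containing $x_1,x_2,x_3$. Thus $f$ is strictly convex on this arc, which contradicts $f(x_1)=f(x_2)=f(x_3)$.

\section{Proof of Theorem~\ref{five}}

Here the level sets of $f$ are assembled from level sets of strictly convex functions, joined by steep walls. We first treat a single wall, in a lemma about functions of one variable. Throughout this section $\eta=10^{-4}$.

Fix continuous functions $\alpha,\beta:\mathbb R\to[0,1]$ such that $\alpha(y)=0$ for $y\le-0.01$, $\alpha(y)=1$ for $y\ge0.01$, $\beta(y)=1$ for $|y-18|\le0.1$, and $\beta(y)=0$ for $|y-18|\ge0.2$. For $y\in\mathbb R$ and $z\ge0$ put
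$$
W(y,z)=\alpha(y)z-\beta(y)\max(z-11,0).
$$
This is a step of height $z$ at $y=0$, with a narrow notch at $y=18$. It has the following properties.
\begin{itemize}
\item[(a)] $0\le W\le z$, and $W$ is $1$-Lipschitz in $z$.
\item[(b)] $W=0$ if $y\le-0.01$.
\item[(c)] $W\ge\min(z,11)$ if $y\ge0.01$, with equality if $|y-18|\le0.1$.
\item[(d)] $W=z$ if $y\ge0.01$ and $|y-18|\ge0.2$.
\end{itemize}

\begin{lem}
\label{wall}
Let $w,y:[0,6]\to\mathbb R$ and $z:\mathbb R\to[0,\infty)$ be $C^2$ functions with $|w''-2|\le\eta$, $|y''-2|\le\eta$ and $|z''|\le\eta$. Then $w(t)\ne W(y(t),z(t))$ for some $t\in T$.
\end{lem}

\begin{proof}
Assume that $w=W(y,z)$ on $T$; then $0\le w\le z$ on $T$. For $u=w$ or $u=y$ and $a,b,t\in[0,6]$, $a\ne b$, we have the interpolation formula
\begin{equation}
\label{interp}
u(t)=\frac{(b-t)u(a)+(t-a)u(b)}{b-a}+\xi\,(t-a)(t-b),\qquad|\xi-1|\le\eta/2,
\end{equation}
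where $\xi$ depends on $u,a,b,t$.

\emph{Case 1: $y(j)\le-0.01$ for some $j\in\{1,2\}$.} Then $w(j)=0$ and $w(j\pm1)\ge0$. Formula~\eqref{interp} with the nodes $j,j+1$ gives $w(6)\ge12\xi>11.5$. With the nodes $j,j+1$ for $t<j$, and $j-1,j$ for $t>j$, it gives $w(t)\le6\xi<7$ for $t=0,1,2,3$.

Since $z\ge0$ and $z''\le\eta$ on the whole line, we have $(z')^2\le2\eta z$, so $\sqrt z$ is $\sqrt{\eta/2}$-Lipschitz. As $z(6)>11.5$ and $\sqrt{11.5}-6\sqrt{\eta/2}>\sqrt{11}$, it follows that $z>11$ on $[0,6]$. By~(c), $y<0.01$ at $0,1,2,3$.

Now~\eqref{interp} with the nodes $0,3$ shows that $y(1),y(2)<-0.01$, so $w(1)=w(2)=0$. By strict convexity $w(0),w(3)>0$, and (b) gives $|y(0)|,|y(3)|<0.01$. Hence $y(6)=2y(3)-y(0)+18\xi$ is within $0.1$ of $18$. By~(c), $w(6)=11$, a contradiction.

\emph{Case 2: $y(1),y(2)>-0.01$.} The function $w-z$ is strictly convex and nonpositive at $0$ and $6$, so $w<z$ at $1,2,3$. By~(d), at each of these three points
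\begin{equation}
\label{alternative}
y<0.01\qquad\text{or}\qquad|y-18|<0.2 .
\end{equation}
So the pair $(y(1),y(2))$ is coordinatewise within $0.2$ of one of $(0,0)$, $(0,18)$, $(18,18)$, $(18,0)$. Then $y(3)=2y(2)-y(1)+2\xi$ is within $0.7$ of $2$, $38$, $20$, $-16$, respectively. Only the last option agrees with~\eqref{alternative}, and in that case $y(6)=5y(2)-4y(1)+20\xi<-50$. Thus $w(3)=w(6)=0$, and~\eqref{interp} gives $w(1)=10\xi<11$. So $w(1)<\min(z(1),11)$, although $y(1)>17$. This contradicts~(c).
\end{proof}

We turn to the construction of $f$. The even functions $x_ix_j$ satisfy
$$
\sum_{i,j}\bigl((x_ix_j)'\bigr)^2=|v\otimes x+x\otimes v|^2=2 .
$$
By Lemma~\ref{corrugation} there are even $h,\phi,\lambda$ with $|h''+\lambda\phi''-2|\le\eta/4$. For $c\in\mathbb R$ put $h_c=h+c\phi$. Fix $r>0$ and $\kappa>0$ such that $\kappa|\lambda''|\le\eta/4$ everywhere and
\begin{equation}
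\label{hc}
|h_c''-2|\le\eta/2\quad\text{wherever }|\lambda-c|\le r .
\end{equation}
Fix also a smooth $1$-periodic function $\chi:\mathbb R\to[0,1]$ that equals $1$ within distance $\frac15$ of $\mathbb Z$ and $0$ within distance $\frac15$ of $\mathbb Z+\frac12$.

Next we choose a small $\epsilon>0$; the constants in $O(\epsilon)$ below depend only on the data just fixed. Finally, let $\theta>0$ be so small that $400\theta^2\le\epsilon^3$, and that each of the functions $\lambda/\epsilon$ and $\epsilon^{-3}h_c$, $|c|\le\max|\lambda|+1$, varies by less than $\frac1{20}$ on any arc of length $6\theta$.

\emph{A continuous sawtooth.} For $\mu\in[0,1]$ and $A=j+a$ with $j\in\mathbb Z$, $|a|\le\frac12$, put
$$
\Theta(A,\mu)=\epsilon^3\mu\,(a+1)-\theta^2\,W\Bigl(\frac{\epsilon^3a}{\theta^2},\frac{\epsilon^3\mu}{\theta^2}\Bigr).
$$
If $|a|\ge\frac1{20}$, then (b) and (d) give $\Theta(A,\mu)=\epsilon^3\mu\,(A-\lfloor A\rfloor)$. In particular $\Theta$ is well defined and continuous. By~(a), it vanishes at $\mu=0$ and is $3\epsilon^3$-Lipschitz in $\mu$.

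\emph{The function $f$.} Put $\psi=\chi(\phi/\epsilon)$. For $n\in\mathbb Z$ and $s\in[n\epsilon^2,(n+1)\epsilon^2]$ define functions on the sphere
$$
A_0=\epsilon^{-3}h_{n\epsilon^2},\qquad A_1=A_0+\tfrac12,\qquad A_2=\epsilon^{-3}h_{(n+1)\epsilon^2}=A_0+\phi/\epsilon .
$$
Let the weights $(\mu_0,\mu_1,\mu_2)$ be equal to
$$
(1,0,0),\qquad(1-\psi,\psi,0),\qquad(0,0,1)
$$
when $s$ is the left end, the midpoint, and the right end of the interval, respectively, and let them be affine in $s$ on each half. For fixed $s$ they are smooth nonnegative functions on the sphere with sum $1$, the weight $\mu_2$ is constant, and $\epsilon^3\mu_i''=O(\epsilon)$. They are $2\epsilon^{-2}$-Lipschitz in $s$. Put
$$
\Psi_s=\sum_{i=0}^2\Theta(A_i,\mu_i).
$$
The definitions agree at the common end of two adjacent intervals. So $\Psi_s(x)$ is continuous on $\mathbb R\times S^{d-1}$, even in $x$, bounded by $3\epsilon^3$, and $18\epsilon$-Lipschitz in $s$. For $18\epsilon<\kappa$ the contraction principle shows that the equation
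\begin{equation}
\label{level}
\kappa\bigl(\lambda(x)-s\bigr)+\Psi_s(x)=0
\end{equation}
has a unique solution $s=f(x)$, and that $f$ is continuous and even.

\emph{Reduction to one wall.} Assume that $f(\gamma(\theta t))=s$ for all $t\in T$. Let $\Gamma=\gamma([0,6\theta])$, and take the functions $A_i,\mu_i$ corresponding to this $s$. By~\eqref{level} and the choice of $\theta$, we have $\lambda-s=O(\epsilon)$ on $\Gamma$. So for small $\epsilon$ each $A_i$ varies by less than $\frac1{20}$ on $\Gamma$, and~\eqref{hc} gives
\begin{equation}
\label{Ai}
|\epsilon^3A_i''-2|\le\eta/2\quad\text{on }\Gamma .
\end{equation}

Call an index $i$ \emph{active} if $\mu_i$ is not identically zero on $\Gamma$ and $A_i$ comes within $\frac1{20}$ of an integer on $\Gamma$. In that case $A_i$ stays within $\frac1{10}$ of this integer on $\Gamma$. At most one index is active:
\begin{itemize}
\item The indices $0$ and $1$ are not both active, since $A_1-A_0=\frac12$.
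\item If $0$ and $2$ were active, then $\phi/\epsilon$ would be within $\frac15$ of $\mathbb Z$ on $\Gamma$, so $\psi=1$ there. But then $\mu_2$ vanishes on $\Gamma$ if $s$ is in the first half of its interval, and $\mu_0$ vanishes on $\Gamma$ if $s$ is in the second half.
\item If $1$ and $2$ were active, then $\phi/\epsilon$ would be within $\frac15$ of $\mathbb Z+\frac12$ on $\Gamma$. But then $\psi=0$, and hence $\mu_1=0$, on $\Gamma$.
\end{itemize}

For an inactive $i$ let $j_i$ be the integer part of $A_i(\gamma(0))$; then $\Theta(A_i,\mu_i)=\epsilon^3\mu_i(A_i-j_i)$ on $\Gamma$. For an active $i$ let $j_i+1$ be the integer near $A_i$, and put
$$
y(t)=\frac{\epsilon^3}{\theta^2}\bigl(A_i(\gamma(\theta t))-j_i-1\bigr),\qquad
z(t)=\frac{\epsilon^3}{\theta^2}\,\mu_i(\gamma(\theta t)).
$$
If no index is active, put $y(t)=t^2$ and $z(t)=0$. In both cases $z$ is defined and nonnegative on all of $\mathbb R$, with $|z''|=O(\epsilon)\le\eta$. Also $|y''-2|\le\eta$ on $[0,6]$, by~\eqref{Ai}. Equation~\eqref{level} at the five points now reads
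\begin{equation}
\label{final}
w(t)=W(y(t),z(t)),\qquad t\in T,
\end{equation}
where $w(t)=\theta^{-2}F(\gamma(\theta t))$ and
\begin{align*}
F&=\kappa(\lambda-s)+\epsilon^3\sum_{i=0}^2\mu_i(A_i-j_i)\\
&=\kappa(\lambda-s)+(1-\mu_2)\epsilon^3(A_0-j_0)+\mu_2\epsilon^3(A_2-j_2)+\bigl(j_0-j_1+\tfrac12\bigr)\epsilon^3\mu_1 .
\end{align*}
Here $\mu_2$ is a constant in $[0,1]$, and $|j_0-j_1+\frac12|\le4$ because $|A_i-j_i|\le2$ on $\Gamma$. Using~\eqref{Ai}, for small $\epsilon$ we obtain
$$
|w''-2|\le\eta/4+\eta/2+O(\epsilon)\le\eta\quad\text{on }[0,6].
$$
So~\eqref{final} contradicts Lemma~\ref{wall}, and Theorem~\ref{five} is proved.

\end{document}
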